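\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bX}{{\bf X}}
\newcommand{\e}{\varepsilon}
\newcommand{\Act}{\operatorname{Act}}

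\begin{document}

\title[Stationarity under thin semigroups]{The Structure of Systems Stationary under Thin Semigroups of Dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis proved that a stationary process whose law is invariant under all dilations of time is built from Bernoulli systems and nilsystems. We prove that invariance under any multiplicative semigroup of polynomial growth is enough. This is the range in which Einsiedler and Fish proved rigidity of invariant measures on the circle, which corresponds to the Gaussian case. The main tool is that Gowers norms control progressions of every length whose common difference is drawn from a measure with $\ell^r$-bounded Fourier coefficients, however sparse its support.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background.}
Let $S\subset\N$ be closed under multiplication. We call a stationary process $\{x_i\}_{i\in\Z}$ \emph{$S$-stationary} if $\{x_{si}\}_{i\in\Z}$ has the same law for every $s\in S$. The case $S=\N$ is strong stationarity, which arose in the work of Furstenberg and Katznelson \cite{FK} on the density Hales--Jewett theorem. Jenvey \cite{Je} showed that ergodic strongly stationary processes are independent, and the general case was treated in \cite{Fr}.

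\begin{theorem}[{\bf Frantzikinakis}]\label{T:Fr}
If a system is strongly stationary, then almost all of its ergodic components split as the product of a Bernoulli system and a totally ergodic pro-nilsystem.
\end{theorem}

Frantzikinakis and Host \cite{FH} found the same building blocks in their work on Sarnak's conjecture, where only dilations congruent to $1$ modulo a fixed integer are available. These arguments average over a dense set of dilations and then apply the theorem of Host and Kra \cite{HK1}.

How few dilations suffice? The question is hard already for Gaussian processes. The complex Gaussian process with spectral measure $\sigma$ is $S$-stationary when $\sigma$ is invariant under multiplication by $S$. It is weak mixing when $\sigma$ has no atoms, and independent only when $\sigma$ is Lebesgue measure. So the powers of $2$ do not suffice, and the case $S=\{2^a3^b\}$ contains Furstenberg's $\times2,\times3$ conjecture. Say that $S$ has \emph{polynomial growth} if for some $\alpha>0$ we have $|S\cap[1,N]|\ge N^\alpha$ for all large $N$. Without an entropy assumption, the best general result that we know for the circle is the following \cite{EF}.

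\begin{theorem}[{\bf Einsiedler and Fish}]
If $S$ has polynomial growth, then an ergodic $S$-invariant probability measure on the circle is Lebesgue measure or has finite support.
\end{theorem}

We prove a structure theorem for all processes in this same range. Below $\cZ$ is the infinite-step Host--Kra factor and $\F_0$ is the algebra of bounded functions of $x_0$ (see Section \ref{S:prelim}).

\begin{MainTheorem}
Let $S$ have polynomial growth and let $\bX$ be an $S$-stationary system.

\noindent (i) Almost every ergodic component of $\bX$ is isomorphic to the direct product of a Bernoulli system and a pro-nilsystem. If every prime divides some element of $S$, the pro-nilsystem is totally ergodic.

\noindent (ii) The factor $\cZ$ is $S$-stationary, and the coordinates are independent over it: for all $f_0,\dots,f_m\in\F_0$,
\begin{equation}\label{E:main}
\E\Big(\prod_{i=0}^m T^if_i\,\Big|\,\cZ\Big)=\prod_{i=0}^m T^i\,\E(f_i|\cZ).
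\end{equation}
In particular, a weak mixing $S$-stationary process is independent.
\end{MainTheorem}

Taking $S=\N$ gives Theorem \ref{T:Fr}. Total ergodicity needs some condition on $S$, since a process of period $q$ is stationary under the integers congruent to $1$ modulo $q$. The proof rests on the following finite statement, in which $\Z_p=\Z/p\Z$.

\begin{theorem}\label{T:thin}
Let $a_1,\dots,a_k$ be distinct integers, $r\in\N$ and $C,\delta>0$. There exist $t\in\N$ and $c>0$ such that the following holds for all large primes $p$. Let $\nu$ be a probability measure on $\Z_p$ with
\begin{equation}\label{E:flat}
\sum_{\xi\in\Z_p}|\widehat\nu(\xi)|^r\le C .
\end{equation}
If $f_1,\dots,f_k\colon\Z_p\to\mathbb C$ are bounded by $1$ and
$\big|\E_{x\in\Z_p}\E_{s\sim\nu}\prod_i f_i(x+a_is)\big|\ge\delta$,
then $\|f_i\|_{U^t}\ge c$ for every $i$.
\end{theorem}

There is no relation between $k$ and $r$. For example, for any fixed $\alpha>0$ condition \eqref{E:flat} holds for multiplicative subgroups of size at least $p^\alpha$ \cite{BGK}, and with high probability for random sets of that size. The earlier methods that we know for such differences need $\alpha$ to approach $1$ as $k$ grows (see for instance \cite{BG}).

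Our proof of Theorem \ref{T:thin} owes a great deal to OpenAI's solution of Rokhlin's multiple mixing problem \cite{OA}. We take three ideas from there: studying a least failure of independence through arrays; saturating the arrays, in the sense of Austin \cite{Au}, while moving whole rows into the conditioning; and extracting unimodular functions from operator identities on a square. Sections \ref{SS:sat}--\ref{SS:exist} adapt these ideas, with full proofs. The final contradiction in \cite{OA} uses the mixing and zero entropy of one transformation, and is not available over a nilfactor. We replace it by the argument of Sections \ref{SS:transport} and \ref{SS:count}.

\begin{remarks}
(i) One would like to assume only that $S$ is not contained in the powers of one integer. We do not prove this; it would imply Furstenberg's conjecture.

(ii) For $S=\N$, the paper \cite{Fr} also describes the extremal systems. Part (ii) of the Main Theorem reduces that problem to the factor $\cZ$, but we do not solve it for general $S$.
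\end{remarks}

\subsection{Format of the paper.}
Section 2 collects the results that we quote. In Section 3 we define admissible arrays and state an independence theorem for them, which is proved in Section 4. In Section 5 we deduce Theorem \ref{T:thin}. In Section 6 we construct measures satisfying \eqref{E:flat} on semigroups of polynomial growth. The Main Theorem is proved in Section 7.

\section{Preliminaries}\label{S:prelim}

\subsection{$S$-stationary systems.}
An invertible system $\bX=(X,\mathcal B,\mu,T)$ on a Lebesgue space is \emph{$S$-stationary} if it has a $T$-generating algebra $\F_0$ of bounded functions such that
\begin{equation}\label{E:S}
\int\prod_{i=0}^mT^if_i\,d\mu=\int\prod_{i=0}^mT^{si}f_i\,d\mu\qquad(s\in S,\ f_i\in\F_0).
\end{equation}
As in \cite{Fr}, we may take $X=[0,1]^\Z$, with $T$ the shift and $\F_0$ the bounded functions of $x_0$. For $s\in S$ the map $(\tau_sx)_i=x_{si}$ preserves $\mu$, and $T\tau_s=\tau_sT^s$. We call a bounded function \emph{$\tau$-invariant} if it is invariant under every $\tau_s$, $s\in S$. Identity \eqref{E:S} holds for all such functions.

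\subsection{Uniformity seminorms.}
For a finite multiset $Q$ of integers let
$$
\|f\|_{t,Q}^{2^t}=\E_{h^0,h^1\in Q^t}\int\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}T^{h_1^{\omega_1}+\dots+h_t^{\omega_t}}f\,d\mu ,
$$
where $\mathcal C$ is complex conjugation. For the rotation on $\Z_p$ and $Q=[1,p]$ this is the Gowers norm $\|f\|_{U^t}$. The Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{E:mono}
\|f\|_{t,Q+Q'}\le\|f\|_{t,Q}.
\end{equation}
As $L\to\infty$, $\|f\|_{t,[1,L]}$ converges to the Host--Kra seminorm $\|f\|_t$. A \emph{pro-nilsystem} is an inverse limit of nilsystems, of possibly unbounded step. For the next theorem see \cite{HK1,HK2}.

\begin{theorem}[{\bf Host and Kra}]\label{T:HK}
Every system has a factor $\cZ$ such that $\E(f|\cZ)=0$ if and only if $\|f\|_t=0$ for all $t$. It is the same for $T$ and $T^s$, it is distal, and it contains the eigenfunctions. Almost all of its ergodic components are pro-nilsystems.
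\end{theorem}

We use a special case of \cite[Theorem 1.23]{TZ}. For a progression $Q=\{nv:|n|\le N\}$ write $\e Q=\{nv:|n|\le\e N\}$.

\begin{theorem}[{\bf Tao and Ziegler}]\label{T:TZ}
For all $t\in\N$ and $c>0$ there is $\e>0$ such that the following holds in every system. If $|f|\le1$ and $Q_1,\dots,Q_n$ are progressions with $\E_i\|f\|_{t,Q_i}\ge c$, then $\E_{i,j}\|f\|_{2t-1,\e Q_i+\e Q_j}\ge\e$.
\end{theorem}

\subsection{Relative Bernoulli extensions.}
The following consequence of \cite{Th} is the one used in \cite[Section 5.3]{Fr}.

\begin{theorem}[{\bf Thouvenot}]\label{T:Th}
Suppose that an ergodic system is generated by a process whose coordinates are independent over a factor ${\bf Y}$. Then it is isomorphic to the direct product of ${\bf Y}$ and a Bernoulli system.
\end{theorem}

\subsection{Exponential sums.}
Write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. We need the multilinear estimate of \cite{Bo}.

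\begin{theorem}[{\bf Bourgain}]\label{T:Bo}
For every $\gamma>0$ there are $\e,\tau>0$ and $k_0\in\N$ with the following property. Let $z_1,\dots,z_{k_0}$ be independent random residues modulo $q$, each uniform on some set. Suppose that $\PP(z_i\equiv\xi\bmod q_1)<q_1^{-\gamma}$ for all $i$, all $\xi$ and all $q_1\mid q$ with $q_1>q^\e$. Then $|\E\,e(bz_1\cdots z_{k_0}/q)|\ll_\gamma q^{-\tau}$ whenever $(b,q)=1$.
\end{theorem}

The assumption that the $z_i$ are uniform can be dropped. Indeed, write a law $\pi$ as $\int_0^1{\bf 1}_{A_u}du$ with $A_u=\{\pi>u\}$, and let $\e$ correspond to $\gamma/2$. The sets with $u|A_u|\ge q^{-\e\gamma/2}$ satisfy the hypothesis with exponent $\gamma/2$. The others carry total mass $O(q^{-1}+q^{-\e\gamma/2}\log q)$.

\section{Arrays}

In this section and the next we fix $k\ge3$ and $r\ge1$.

\subsection{Definitions.}\label{SS:def}
Let $V$ be the free abelian group with basis $e_1,e_2,\dots$. We call the indices \emph{axes}, and put $e_I=\sum_{j\in I}e_j$. Let $\mathfrak S$ be the group of finitely supported permutations of the axes.

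Suppose that $V\rtimes\mathfrak S$ acts on a standard probability space $(\Omega,\F,\PP)$, preserving $\PP$. The translations $T^v$ act on functions and on $\sigma$-algebras by composition, and $\I$ denotes the $\sigma$-algebra of $V$-invariant sets. For finite $J\subset\N$, let $\F_J$ consist of the sets invariant under all permutations that fix $J$ pointwise. For infinite $J$, let $\F_J$ be the join of the $\F_{J'}$ over finite $J'\subset J$.

An \emph{array} is such an action with $\F_\N=\F$, together with an invariant $\sigma$-algebra $\U$, called the \emph{base}. For finite $J$ the operator $\E(\cdot|\F_J)$ is a limit of averages over permutations. From this and the definitions we get the following standard facts.
\begin{enumerate}
\item[(a)] $\E(\E(F|\F_J)|\F_{J'})=\E(F|\F_{J\cap J'})$. In particular, as $j$ ranges outside $J$, the copies of an $\F_{J\cup\{j\}}$-measurable variable are independent and identically distributed over $\F_J$.
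\item[(b)] $\E(\cdot|\F_J)$ commutes with $\E(\cdot|\U)$ and with $\E(\cdot|\I)$.
\item[(c)] $T^v\F_J=\F_J$ if $v$ is supported in $J$.
\item[(d)] If $J$ is finite, then $\F_{J^c}$, with the axes in $J^c$ and the base $\U\cap\F_{J^c}$, is a copy of the whole array.
\end{enumerate}

\begin{definition}
An array is \emph{admissible} if the following hold for every axis $j$ and every set $I$ of $r$ axes.
\begin{enumerate}
\item[(A)] Any $k-1$ of the $\sigma$-algebras $T^{ae_j}\F_{\{j\}^c}$, $a\in\Z$, are independent over $\U$.
\item[(B)] The $\sigma$-algebras $T^{ne_I}\F_{I^c}$, $n\in\Z$, are independent over $\U$.
\item[(C)] Let $J$ be finite and disjoint from $I$, and let $b\ne0$. If $w\in L^\infty(\F_{J\cup I})$ and $F\in L^\infty(\F_{I^c})$, then $\E(w\cdot T^{be_I}F|\F_{I^c})$ is $\F_J\vee\I$-measurable.
\end{enumerate}
\end{definition}

In our application $T^{e_j}$ is translation by a random $s_j\sim\nu$. Conditions (B) and (C) then reflect the fact that a sum of $r$ such steps has bounded density.

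\begin{theorem}\label{T:array}
In an admissible array, any $k$ of the $\sigma$-algebras in {\rm(A)} are independent over $\U$.
\end{theorem}

\subsection{Saturation.}\label{SS:sat}
An \emph{extension} of an array is an array $(\Omega',\F',\U')$ that contains $\F$ as an equivariant factor, with $\U\subset\U'$ and $\E(F|\U')=\E(F|\U)$ for $F\in L^2(\F)$. A \emph{frame} is a $\sigma$-algebra $\U\vee\bigvee_{v\in W}T^v\F_J$, where $W\subset V$ is finite and $J$ is finite or cofinite. Each frame is contained in the corresponding frame of an extension. An admissible array is \emph{saturated} if, for every $F\in L^2(\F)$ and every frame, the conditional expectation of $F$ on that frame is the same in every admissible extension.

\begin{lemma}\label{L:sat}
Every admissible array has a saturated extension.
\end{lemma}
\begin{proof}
There are countably many frames. Build a sequence of admissible extensions, and choose a countable dense set of functions at each stage. Treat every pair consisting of such a function and a frame infinitely often. At step $n$, bring the norm of the relevant conditional expectation within $1/n$ of its supremum over admissible extensions of the current stage.

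Give the inverse limit the join of the bases. For a function from a finite stage, the conditional expectations on the base and on each $\F_J$ do not change afterwards. So the limit satisfies (A)--(C) and extends every stage. An admissible extension of the limit also extends every stage, so it cannot increase any of the norms. By Pythagoras' theorem it leaves the conditional expectations unchanged.
\end{proof}

\subsection{Locality.}
To \emph{forget} a finite set $J$ of axes is to keep the space and the base, and retain only the action of the other axes. The new $\F_{J'}$ is the old $\F_{J\cup J'}$. The new array is admissible if the old one is, and it is an extension of the old one by (d).

We also need to enlarge the base. Put $\mathcal H_a=T^{ae_1}\F_{\{1\}^c}$ and $\U_R=\U\vee\bigvee_{c\in R}\mathcal H_c$.

\begin{lemma}\label{L:roll}
Let the array be saturated, let $R\subset\Z$ with $|R|\le k-2$, and let $a\notin R$. Forget axis $1$ and replace the base by $\U_R$. The result is an admissible extension of the copy $\mathcal H_a$ of the original array.
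\end{lemma}
\begin{proof}
It is an extension by (A) and (b), and (C) does not involve the base. We prove (A) and (B) by induction on $|R|$, the case $R=\emptyset$ being clear.

Both conditions assert the independence of finitely many $\sigma$-algebras $\cO_w=T^w\F_{I^c}$, $w\in W$, where $I$ is a finite set of axes not containing $1$ and each $w$ is supported in $I$. Put
$$
\cO=\bigvee_w\cO_w,\qquad \cA_w=\bigvee_{c\in R}T^{w+ce_1}\F_{(I\cup\{1\})^c}\subset\cO_w\cap\U_R,\qquad\cA=\bigvee_w\cA_w .
$$
Let $c\in R$ and $F_c\in L^\infty(\mathcal H_c)$. By induction, $\U_{R\setminus\{c\}}$ gives an admissible extension of $\mathcal H_c$. Saturation then shows that $\E(F_c|\U_{R\setminus\{c\}}\vee\cO)$ is $\U\vee\cA$-measurable. Applying this to one factor at a time, we see that $\E(\prod_{c\in R}F_c|\U\vee\cO)$ is $\U\vee\cA$-measurable. Hence $\cO$ has the same conditional law over $\U_R$ as over $\U\vee\cA$.

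The $\cO_w$ are independent over $\U$, and $\cA_w\subset\cO_w$. So they are independent over $\U\vee\cA$, and therefore over $\U_R$.
\end{proof}

Let $y_0$ be a random variable generating $\F_\emptyset$, and put $y_v=T^vy_0$. Fix distinct integers $a_1=0,a_2,\dots,a_k$. A \emph{line} in direction $j$ is a tuple $(w+a_ie_j)_{i\le k}$. A \emph{square} is a $k\times k$ matrix $(w+a_ie_j+a_{i'}e_{j'})_{i,i'\le k}$ with $j\neq j'$. Its rows and columns are lines. Let $\PP_\omega$ be the conditional law of $(y_v)_{v\in V}$ given $\U$.

\begin{proposition}\label{P:local}
In a saturated array, almost every $\PP_\omega$ has the following properties. They also hold with rows and columns exchanged.
\begin{enumerate}
\item[(P1)] Any $k-1$ rows of a square are independent.
\item[(P2)] Given all rows of a square but one, any $k-1$ entries of the remaining row are independent. The conditional law of each entry depends only on its own column.
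\end{enumerate}
\end{proposition}
\begin{proof}
Property (P1) follows from (A). For (P2) we may assume that the square lies along axes $1$ and $2$. Take the extension of Lemma \ref{L:roll}, and forget a further finite set $J\subset\{3,4,\dots\}$. Let $F$ be a bounded function of $y_{ae_1+be_2}$, and let $W\subset\Z$ be finite. Saturation gives
$$
\E\Big(F\,\Big|\,\U_R\vee\bigvee_{w\in W}T^{we_2}\F_{\{1\}\cup J}\Big)=\E\big(F\,\big|\,\U,\ (y_{ae_1+we_2})_{w\in W}\big).
$$
Let $J$ increase to $\{3,4,\dots\}$. The conditioning on the left then includes all entries with first coordinate in $R$ or second coordinate in $W$. Take $W$ to index $k-1$ of the rows. Reveal $k-1$ entries of the remaining row one at a time, with $R$ indexing those already revealed. This gives (P2).
\end{proof}

\section{Independence along lines}

In this section the array is saturated. Unless we say otherwise, we work under a typical measure $\PP_\omega$.

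\subsection{Exact labels.}\label{SS:exist}
A \emph{label} at $v$ is a function of $y_v$ of modulus one, taken up to a constant factor. It is \emph{exact} along a line $\lambda\ni v$ if there are labels at the other points of $\lambda$, its \emph{partners}, such that the product of all $k$ labels is constant.

Since any $k-1$ points of a line are independent, the partners are unique. Passing to a partner is thus an isomorphism between groups of exact labels. The absolute means $m_i$ of the $k$ labels satisfy $m_i=\prod_{l\ne i}m_l$, so they are all $0$ or all $1$. Hence distinct labels at $v$ that are exact along $\lambda$ are orthogonal, and there are countably many of them.

Let $H_v$ be the space of square integrable functions of $y_v$ with mean zero. Let $\Act_v(\lambda)\subset H_v$ be the orthogonal complement of the kernel of $f\mapsto\E(f|y_{\lambda\setminus\{v\}})$.

\begin{lemma}\label{L:operator}
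Let $\lambda,\kappa,\kappa'$ be lines through $v$ in different directions.

\noindent (i) The projections onto $\Act_v(\lambda)$ and $\Act_v(\kappa)$ commute.

\noindent (ii) If $\Act_v(\lambda)\cap\Act_v(\kappa)\cap\Act_v(\kappa')\ne0$, then some nontrivial label at $v$ is exact along both $\kappa$ and $\kappa'$.
\end{lemma}
\begin{proof}
Consider the square spanned by $\lambda$ and $\kappa$. Number it so that $\lambda$ is row $1$ and $\kappa$ is column $1$; any other row may serve as row $2$. Let $p_j$ denote the entries of column $j$ in rows $3,\dots,k$. By (P1), the formula
$$
(K_jf)(y_{2j})=\E(f(y_{1j})\,|\,y_{2j},p_j)
$$
defines a contraction $K_j=K_j(p_j)\colon H_{1j}\to H_{2j}$. Its adjoint is given by the same formula with the two rows exchanged. For $i=1,2$ put $\Lambda_i(f_1,\dots,f_k)=\E\prod_jf_j(y_{ij})$, which is a bounded form on $\prod_jH_{ij}$. The kernel of $\Lambda_1$ in the first slot is $\Act_v(\lambda)^\perp$.

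We compute the expectation of $f_t(y_{1t})\prod_{j\ne t}g_j(y_{2j})$ given $p=(p_j)$ in two ways. First we apply (P2) to row $1$, and then we apply it to row $2$. Each of these rows is independent of $p$, so for almost every $p$ and every $t$,
\begin{equation}\label{E:rect}
\Lambda_2(g_1,\dots,K_tf_t,\dots,g_k)=\Lambda_1(K_1^*g_1,\dots,f_t,\dots,K_k^*g_k).
\end{equation}
The same holds with the rows exchanged. Let $K_j'$ correspond to another typical value $p'$. Combining the two identities gives
\begin{equation}\label{E:move}
\Lambda_1(f_1,\dots,K_t'^*K_tf_t,\dots,f_k)=\Lambda_1(K_1^*K_1'f_1,\dots,f_t,\dots,K_k^*K_k'f_k).
\end{equation}

{\bf Step 1.} Put $P_j=K_j^*K_j$, and let $E_j=\lim_nP_j^n$ be the projection onto its fixed vectors. Apply \eqref{E:move} with $p'=p$, first for $t=1$ and then for $t=2$. We get
$$
\Lambda_1(P_1f_1,f_2,\dots,f_k)=\Lambda_1(P_1f_1,f_2,P_3^2f_3,\dots,P_k^2f_k).
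$$
By iterating, we may insert $E_3,\dots,E_k$ in the left side. Using slot $3$ in place of slot $2$, we may also insert $E_2$. Once these projections are present, \eqref{E:move} shows that powers of $P_1$ in the first slot have no effect. The same argument applies to every slot $t$, so
\begin{equation}\label{E:proj}
\Lambda_1(f_1,\dots,P_tf_t,\dots,f_k)=\Lambda_1(E_1f_1,\dots,E_kf_k).
\end{equation}
The left side depends only on $p_t$. As $p_1$ and $p_2$ are independent, the form in \eqref{E:proj} does not depend on $p$.

By \eqref{E:move}, the self-adjoint operator $P_1$ preserves $\Act_v(\lambda)^\perp$, and hence $\Act_v(\lambda)$. By \eqref{E:proj}, its restriction to $\Act_v(\lambda)$ is a projection that does not depend on $p_1$. The average of $P_1$ over $p_1$ is the operator
$$
Bf=\E\big(\E(f|y_{\kappa\setminus\{v\}})\,\big|\,y_v\big),
$$
whose range has closure $\Act_v(\kappa)$. So $B$ preserves $\Act_v(\lambda)$ and agrees there with $P_1$. This proves (i).

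{\bf Step 2.} Obtain $p'$ from $p$ by keeping $p_3,\dots,p_k$ and resampling $(p_1,p_2)$. By (P1), $p_1$ and $p_1'$ are independent. Put $U=K_1'^*K_1$. The range of $K_2^*$ lies in the closure of the range of $P_2$. So \eqref{E:proj} allows us to drop $P_3,\dots,P_k$ from \eqref{E:move}, and
$$
\Lambda_1(Uf_1,f_2,f_3,\dots)=\Lambda_1(f_1,K_2^*K_2'f_2,f_3,\dots).
$$
For bounded real $g$ let $K_g=\E\,g(p_1)K_1(p_1)$. This operator is Hilbert--Schmidt, because $y_{11}$ and $y_{21}$ are independent. Averaging the last identity, we see that $K_{g'}^*K_g$ acting in slot $1$ of $\Lambda_1$ can be replaced by a bounded operator acting in slot $2$. In the same way it can be replaced by one acting in slot $3$.

Consider all the operators $K_{g'}^*K_g$, for both $\kappa$ and $\kappa'$ and for every choice of row $2$. This family is closed under adjoints and preserves $\Act_v(\lambda)$. Any two of its members commute on $\Act_v(\lambda)$, as we see by moving one to slot $2$ and the other to slot $3$. Since they are compact, $\Act_v(\lambda)$ has an orthonormal basis of joint eigenvectors.

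{\bf Step 3.} Let $\chi$ be a vector of this basis. Since $g$ and $g'$ are arbitrary, $U\chi=\xi\chi$ for almost every $(p_1,p_1')$, with $\xi$ a scalar. Likewise $U^*\chi=\bar\xi\chi$. By Step 1 applied to row $2$, the operators $K_1'K_1'^*$ and $K_1K_1^*$ have the same effect in the first slot of $\Lambda_2$. Together with \eqref{E:rect}, this shows that $U^*U=P_1^2=B$ on $\Act_v(\lambda)$. Hence $B\chi=|\xi|^2\chi$, and $|\xi|$ is either $0$ or $1$.

If $\xi=0$, then $\chi\perp\Act_v(\kappa)$. If $|\xi|=1$, then $K_1\chi$ and $K_1'\chi$ are proportional unit vectors. So $K_1(p_1)\chi=\zeta(p_1)\chi_2$ with $|\zeta|=1$ and $\chi_2$ fixed. This conditional expectation has the same norm as $\chi$, and therefore
$$
\chi(y_{11})=\zeta(p_1)\chi_2(y_{21}).
$$
As $y_{11}$ and $y_{21}$ are independent, $|\chi|=1$. Row $2$ was arbitrary, so $\chi(y_{11})$ is a product of labels at the $k-1$ independent points of $\kappa\setminus\{v\}$. That is, $\chi$ is exact along $\kappa$.

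The same alternative holds for $\kappa'$. So the intersection in (ii) is spanned by the basis vectors that are exact along both lines.
\end{proof}

Let $\lambda_j$ be the line in direction $j$ whose first point is $0$.

\begin{lemma}\label{L:exist}
Suppose that the points of $\lambda_1$ are not independent over $\U$. Then, with positive probability, some nontrivial label at $0$ is exact along $\lambda_1$ and $\lambda_2$.
\end{lemma}
\begin{proof}
Let $\Pi_j$ be the projection onto $\Act_0(\lambda_j)$. For some fixed bounded function $f$ of $y_0$, the variable $\e_j=\|\Pi_j(f-\E_\omega f)\|$ is positive with positive probability. The sequence $(\e_j)$ is exchangeable, so $\sum_j\e_j^2=\infty$ with positive probability. The projections $\Pi_j$ commute, so on this event some three of them have a nonzero product. Now apply Lemma \ref{L:operator}(ii) and permute the axes.
\end{proof}

\subsection{Moving labels.}\label{SS:transport}

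\begin{lemma}\label{L:flat}
Suppose that a label is exact along two lines in different directions. Then it extends to a labelling of the square they span in which the product along every row and every column is constant.
\end{lemma}
\begin{proof}
Let the label be $\chi_{11}$, with partners $\chi_{1j}$ and $\chi_{i1}$. Up to a constant,
$$
\prod_{i\ge2}\chi_{i1}=\prod_{j\ge2}\chi_{1j}.
$$
The right side is a function of columns $2,\dots,k$. Given these columns, the factors on the left are independent by (P2), so each of them is determined. By (P2) again, $\chi_{i1}=\Phi_i(y_{i2},\dots,y_{ik})$. Similarly $\chi_{1j}=\Phi_j'(y_{2j},\dots,y_{kj})$.

Thus $\prod_i\Phi_i=\prod_j\Phi'_j$ up to a constant, as functions of the independent entries $y_{ij}$ with $i,j\ge2$. Fixing all rows but one, we find labels $\chi_{ij}$ with $\Phi_i=\prod_{j\ge2}\overline{\chi_{ij}}$. Then $\Phi'_j=\prod_{i\ge2}\overline{\chi_{ij}}$ up to a constant.
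\end{proof}

A \emph{move} replaces a label by one of its partners along a line. Say that a label at $v$ has \emph{type} $(j,i)$ if it is exact along the line in direction $j$ whose $i$-th point is $v$. By Lemma \ref{L:flat}, moves in different directions commute, and a move in direction $j'$ preserves type $(j,i)$ for every $j\ne j'$.

We use axis $1$ only to index the labels. Let $\cL_v$ be the countable group of labels at $v$ of type $(1,1)$. Moves in directions $j\ge2$ respect these groups. The group $\cL_0$ is determined by the conditional law of $\lambda_1$, which is $\F_{\{1\}}$-measurable. By the Lusin--Novikov theorem it has an $\F_{\{1\}}$-measurable enumeration $(\chi_0^m)_{m\in\N}$. Translating gives an enumeration $(\chi_v^m)$ of each $\cL_v$. If there are repetitions, the index of a label means its least index.

The next lemma lets us move a label along overlapping lines in the same direction. It is the only place where (C) is used.

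\begin{lemma}\label{L:role}
Almost surely, a label in $\cL_v$ of type $(j,i)$ with $j\ge2$ has type $(j,i')$ for every $i'$.
\end{lemma}
\begin{proof}
In this proof we work under $\PP$. Fix $i'$, and let $\Psi_j(v,m)$ be the indicator that $\chi_v^m$ has type $(j,i')$. The variables $\Psi_j(0,m)$, $j\ge2$, are $\F_{\{1,j\}}$-measurable copies of one another. Put $q=\E(\Psi_j(0,m)|\F_{\{1\}})$.

{\bf Step 1.} We show that $\Psi_j(0,m)$ is $\F_{\{1\}}\vee\I$-measurable. Choose a set $I$ of $r$ axes, none equal to $1$ or $j$, and choose $i''\ne i'$. Put $b=a_{i''}-a_{i'}$. On the event that $\Psi_l(0,m)=1$ for all $l\in I$, move $\chi_0^m$ from position $i'$ to position $i''$ along each axis of $I$ in turn. Let $w_{m'}$ be the indicator that this event occurs and the resulting label has index $m'$. These moves preserve type $(j,i')$, so
$$
w_{m'}\Psi_j(0,m)=w_{m'}T^{be_I}\Psi_j(0,m').
$$
Condition on $\F_{I^c}$ and sum over $m'$. By (a), the left side becomes $q^r\Psi_j(0,m)$. By (C), the right side becomes $\F_{\{1\}}\vee\I$-measurable. Since $\Psi_j(0,m)=0$ on $\{q=0\}$, the claim follows. By (b), we may replace $\I$ by $\I\cap\F_{\{1,j\}}$.

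{\bf Step 2.} Choose finite-valued variables $c_j^{(n)}$, $n\in\N$, that generate finer and finer partitions increasing to $\I\cap\F_{\{1,j\}}$. Choose them to be copies of one another as $j$ varies. Among the axes $l\ne1,j$ with $c_l^{(n)}=c_j^{(n)}$, consider the frequency of those with $\Psi_l(0,m)=1$. By (a) and the law of large numbers, it equals $\E(\Psi_j(0,m)|\F_{\{1\}},c_j^{(n)})$. By Step 1, this tends to $\Psi_j(0,m)$ as $n\to\infty$.

The variables $c_l^{(n)}$ are translation invariant. So almost surely, for all $v$ and $m$, the same rule recovers $\Psi_j(v,m)$ from the sequence $(\Psi_l(v,m))_{l\ne1,j}$. A move in direction $j$ preserves this sequence, and hence preserves type $(j,i')$.

Finally, a label of type $(j,i)$ can be moved to position $i'$ of its line, where it has type $(j,i')$. So it had that type before the move.
\end{proof}

For $j\ge2$ let $\cL_v^j\subset\cL_v$ be the group of labels that are exact in direction $j$. By Lemma \ref{L:role}, every move in direction $j$ is defined on the whole of $\cL_v^j$, and maps it isomorphically onto the corresponding group at the new point. A \emph{loop} is a finite sequence of moves that returns to its starting point.

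\begin{lemma}\label{L:comm}
Almost surely, any two loops at $0$ in direction $j\ge2$ commute on $\cL_0^j$.
\end{lemma}
\begin{proof}
Fix two sequences of moves, and let $h_l,h_l'$ be the corresponding loops in direction $l$. Fix $\chi=\chi_0^m$. For each $l\geq2$, record whether $\chi\in\cL_0^l$ and, if so, the indices of $h_l\chi$, $h_l'\chi$ and $h_l'h_l\chi$. These records take countably many values and form an exchangeable sequence. So almost surely the record of $j$ is also the record of some $l\ne j$. Loops in different directions commute, and thus
$$
h_jh_j'\chi=h_jh_l'\chi=h_l'h_j\chi=h_l'h_l\chi=h_j'h_j\chi .\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{T:array}.}\label{SS:count}
By symmetry, approximation and forgetting finitely many axes, it suffices to show that the points of $\lambda_1$ are independent over $\U$ in every admissible array. By Lemma \ref{L:sat} we may assume that the array is saturated. Suppose that the points are not independent.

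Let $I=\{2,\dots,r+1\}$. By Lemma \ref{L:exist} and (a), with positive probability the group $\bigcap_{j\in I}\cL_0^j$ contains a nontrivial label $\chi$. Fix a typical $\omega$ in this event, and write labels additively. Let $g$ be the greatest common divisor of the $a_i$, and put $\ell=(\max a_i-\min a_i)/g$. Moves in the directions of $I$ connect all points of $g\Z^I$.

Moves in different directions commute, so every loop at $0$ is a product of loops in single directions. By Lemma \ref{L:comm}, the loops at $0$ therefore act on $\bigcap_{j\in I}\cL_0^j$ through an abelian group $\Gamma$. Put $N_0=\Z[\Gamma]\chi$. This is a free module of rank one over the nonzero commutative ring $\cR=\Z[\Gamma]/\operatorname{Ann}(\chi)$.

Move $N_0$ to each $v\in g\Z^I$. Since $\Gamma$ is abelian, neither the image $N_v$ nor its $\cR$-module structure depends on the path. All moves are $\cR$-linear. Let $M$ be the quotient of $\bigoplus_vN_v$ by the relations saying that, along any line in a direction of $I$, a label and its partners sum to zero. Then $M$ is an $\cR$-module.

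Each relation expresses a label at either end of a line in terms of labels at the other points. So $M$ is generated by the $N_v$ with $v\in g\{0,\dots,\ell-1\}^I$, and hence by $\ell^r$ elements. Over a nonzero commutative ring, any $\ell^r+1$ elements of such a module are linearly dependent. So there are labels $\psi_n\in N_{nge_I}$, $0\le n\le\ell^r$, not all trivial, whose sum is zero in $M$.

The defining relations of $M$ hold for the labels as functions. Hence $\prod_n\psi_n(y_{nge_I})$ is constant under $\PP_\omega$. But by (B) the factors are independent, and one of them is not constant. This is a contradiction. \qed

\section{Progressions with thin differences}

\begin{proof}[Proof of Theorem \ref{T:thin}]
If the theorem fails, there are counterexamples with $p_n\to\infty$ in which one of the functions has $U^n$ norm at most $1/n$. Form the Loeb ultraproduct of the spaces $\Z_{p_n}\times\Z_{p_n}^\N$. Its points are written $(x,s_1,s_2,\dots)$, where $x$ is uniform and the $s_j$ are independent with law $\nu_n$.

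For finite $J$, let $\G_J$ be generated by the ultralimits of uniformly bounded functions of $x$ and $(s_j)_{j\in J}$. For infinite $J$ take joins. Let $T^{e_j}$ add $s_j$ to $x$, and let $\mathfrak S$ permute the $s_j$. Conditional expectation on $\G_J$ is computed by averaging over the other $s_j$. So these are the $\sigma$-algebras of Section \ref{SS:def}.

{\bf Step 1.} Call a bounded function $F$ \emph{uniform} if $\E_s\|F(\cdot,s)\|_{U^t}$ has ultralimit $0$ for every $t$. Let $\U$ be the invariant $\sigma$-algebra generated by the ultralimits of the dual functions
$$
\E_{h\in\Z_p^t}\prod_{\omega\in\{0,1\}^t\setminus\{0\}}F_\omega(x+\omega\cdot h,s),\qquad t\in\N,
$$
with bounded $F_\omega$. Then $F$ is uniform if and only if $\E(F|\U)=0$. One direction holds because the $2^t$-th power of the $U^t$ norm is the inner product of $F$ with a dual function. The other holds because products of dual functions have bounded dual norm \cite[Section 6]{GT}.

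To prove independence over $\U$ for the $\sigma$-algebras in (A) or (B), it is thus enough to show that a product of functions, one from each, is uniform as soon as one factor is. We write $\Delta_z$ for the $t$-fold multiplicative derivative in $x$ along $z\in\Z_p^t$, and take all functions to be bounded by $1$.

{\bf Step 2.} We check (B). By \eqref{E:flat}, the variable $h=\sum_{j\in I}s_j$ has density at most $C$. Let $F_0,\dots,F_L$ be functions that do not depend on $s_I$, and fix the other parameters. By the generalized von Neumann inequality, for each $n_0$,
$$
\E_{s_I}\Big\|\prod_{n=0}^LF_n(\cdot+nh)\Big\|_{U^t}^{2^t}\le C\,\E_z\E_{x,h\in\Z_p}\prod_{n=0}^L\Delta_zF_n(x+nh)\le C\,\E_z\|\Delta_zF_{n_0}\|_{U^L}.
$$
The right side is at most $C\|F_{n_0}\|_{U^{t+L}}$, as required.

We check (C). By the density bound, the conditional expectation in (C) has the form $\E_{x'\in\Z_p}K(x,s_J,x')F(x',s)$ with $|K|\le C$. Replace the average by one over $m$ randomly chosen points $x'$. For a suitable choice, the error in $L^2$ is $O(m^{-1/2})$. Each resulting term is a $\G_J$-measurable function times a translation invariant one.

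{\bf Step 3.} We show by induction on $k\geq2$ that any $k$ of the $\sigma$-algebras $T^{ae_j}\G_{\{j\}^c}$ are independent over $\U$. For $k=2$, let $a\ne0$. Fourier expansion and H\"older's inequality give
$$
\E_{s\sim\nu}\|F\cdot F'(\cdot+as)\|_{U^t}^{2^t}=\E_z\E_x\E_{s\sim\nu}\Delta_zF(x)\Delta_zF'(x+as)\le C^{1/r}\,\E_z\|\Delta_zF\|_{U^2}^{1/r}.
$$
So the product is uniform if $F$ is.

Let $k\ge3$, and assume the statement for $k-1$. Given $k$ test functions, enclose them in a separable invariant $\sigma$-algebra that is closed under $\E(\cdot|\U)$ and contains the functions needed to witness (C). This is achieved by countably many enlargements. The $\sigma$-algebra is also closed under each $\E(\cdot|\G_J)$, since these are limits of averages over permutations. A standard model of it is an admissible array, and Theorem \ref{T:array} completes the induction.

Now apply this to the ultralimits of the functions $f_i$. One of them is uniform, so $\E\prod_iT^{a_ie_1}f_i=0$. This contradicts the lower bound $\delta$.
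\end{proof}

\section{Measures on semigroups of polynomial growth}

\begin{proposition}\label{P:measure}
Let $S$ have polynomial growth, and let $m_0\ge2$. There are $r$ and $C$ such that, for arbitrarily large $N$, there exist $D\in\N$ and a probability measure $\nu$ on $[1,N]$ with the following properties. We have $D\cdot\operatorname{supp}\nu\subset S$, and the reduction of $\nu$ modulo any prime $p\in(N,m_0N]$ satisfies \eqref{E:flat}.
\end{proposition}

The measure will be a multiplicative convolution over all scales. The factor $D$ collects the common divisors that elements of $S$ may have.

\subsection{Blocks.}
Let $\alpha\le1$ be the growth exponent, and put $\kappa=\alpha/4$ and $M_i=2^{2^i}$. We claim that for every $i\ge i_0$ there are $d_i,Y_i\in\N$ and $A_i\subset[1,M_i]$ with the following properties:
\begin{enumerate}
\item $d_iA_i\subset S$, $|A_i|\ge M_i^{\alpha/2}$, and $A_i\subset[Y_i,(1+2^{-i})Y_i]$;
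\item all prime factors of elements of $A_i$ exceed $2^{i/2}$;
\item for every $d$, the proportion of $A_i$ divisible by $d$ is at most $d^{-\kappa}$.
\end{enumerate}
To see this, sort the elements of $S\cap[1,M_i]$ by the short interval that contains them and by their $2^{i/2}$-smooth part. There are $M_i^{o(1)}$ classes. Divide the largest class by its common smooth part, obtaining a set $A$. Choose $d$ to maximize $d^\kappa|A\cap d\Z|$, and put $A_i=(A\cap d\Z)/d$. Note that $M_i^{\alpha/2}\le Y_i\le M_i$.

A \emph{factor of level $i$} is a uniformly random element of $A_i$, and all factors are independent. Let $m$ be a large constant depending on $\alpha$. Implied constants may depend on $m$ and $S$.

Let $u$ be a product with at most $2m$ factors of each level. Then for all $q\in\N$ and $G,\eta>0$,
\begin{equation}\label{E:gcd}
\PP\big(\gcd(u,q)\ge G\big)\ll_\eta q^\eta G^{-\kappa/2}.
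\end{equation}
Indeed, by (2) and (3), a factor $a$ of level $i$ satisfies
$$
\E\gcd(a,q)^{\kappa/2}\le\prod_{\ell\mid q,\ \ell>2^{i/2}}(1-\ell^{-\kappa/2})^{-1},
$$
where $\ell$ runs over primes. A given prime $\ell$ appears for $O(\log\ell)$ of the factors, so its total contribution is $O(1)$. Hence $\E\gcd(u,q)^{\kappa/2}\ll_\eta q^\eta$, and \eqref{E:gcd} follows.

Let $X_j$ be the product of $m$ factors of each level $i_0\le i\le j$, and put $L_j=\prod_{i\le j}Y_i^m$. Then
$$
L_j\le X_j\ll L_j,\qquad M_j^{m\alpha/2}\le L_j\le M_j^{2m}.
$$
Let $\nu_j$ be the law of the product of two independent copies of $X_j$. Put $N_j=L_j^2$, and define the \emph{height} $H_j(\theta)=\min_{q\ge1}(q+N_j\|q\theta\|)$.

\subsection{Fourier decay.}
Put $\e=\alpha/800$.

\begin{lemma}\label{L:minor}
If $m$ is large enough, there is $\tau>0$ such that, for all large $j$, we have $|\widehat\nu_j(\theta)|\le N_j^{-\tau}$ whenever $H_j(\theta)>N_j^\e$.
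\end{lemma}
\begin{proof}
{\bf Step 1.} Let $z$ be the product of one factor of each level up to $j$, and let $q_1\le M_j$ be large. Choose $i$ with $q_1^{1/4}<M_i\le q_1^{1/2}$, and write $z=au$ with $a$ of level $i$. If $\gcd(u,q_1)\le q_1^{1/2}$, then $u$ and the residue of $z$ modulo $q_1$ determine $a$. With \eqref{E:gcd} this gives $\PP(z\equiv\xi\bmod q_1)<q_1^{-\gamma}$, where $\gamma=\gamma(\alpha)>0$.

Let $k_0=k_0(\alpha)$ be given by Theorem \ref{T:Bo}, for general laws. Let $X$ be any subproduct of $X_j$ that contains at least $k_0$ factors of each level, and put $\varphi_X(\theta)=\E\,e(\theta X)$. Apply Theorem \ref{T:Bo} to $k_0$ copies of $z$, and \eqref{E:gcd} to the remaining factors of $X$. We get
\begin{equation}\label{E:rational}
|\varphi_X(b/q)|\ll q^{-\tau_1}\qquad(q\le M_j,\ (b,q)=1),
\end{equation}
with $\tau_1=\tau_1(\alpha)>0$.

{\bf Step 2.} Put $\eta=\e/12$, and take $m\ge k_0/\eta$. Write $c_n(X)=\int_0^1|\varphi_X|^{2n}$. We show that, for some $n$ independent of $j$,
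\begin{equation}\label{E:nearflat}
c_n(X_j)\ll L_j^{-1+3\eta}.
\end{equation}
Let $B$ be the sum of $n$ independent copies of $X-X'$, where $X'$ is an independent copy of $X$. Then $c_n(X)=\PP(B=0)=\max_b\PP(B=b)$. For $n$ large, \eqref{E:rational} gives $\PP(d\mid B)\ll1/d$ for all $d\le M_j$. Hence for $a,a'\in A_i$ with $i\le j$,
$$
\int_0^1|\varphi_X(a\theta)|^{2n}|\varphi_X(a'\theta)|^{2n}d\theta=\PP(aB=a'B')\ll\frac{\gcd(a,a')}{Y_i}\,c_n(X).
$$
By \eqref{E:gcd}, for large $i$ a random pair from $A_i$ has $\gcd(a,a')>Y_i^\eta$ with probability at most $Y_i^{-\eta\kappa/3}$. So among $w=\lceil3/(\eta\kappa)\rceil$ independent pairs, the smallest greatest common divisor has mean $O(Y_i^\eta)$.

Now let $a$ be a further factor of level $i$. Jensen's inequality gives $|\varphi_{Xa}(\theta)|^{2n}\le\E_a|\varphi_X(a\theta)|^{2n}$. Raise this to the power $2w$, expand, keep only the best pair, and integrate. We obtain
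$$
c_{2wn}(Xa)\ll Y_i^{-1+\eta}c_n(X).
$$
Jensen's inequality also gives $c_n(Xa)\le c_n(X)$.

Choose $\ell$ with $2^{-\ell}\le\alpha\eta/4$, so that $L_{j-\ell}\le L_j^\eta$. Start with $k_0$ factors of each level. Append the remaining factors of the top $\ell$ levels using the first bound, and all other factors using the second. The first bound is used a bounded number of times, and \eqref{E:nearflat} follows.

{\bf Step 3.} Let $\beta$ be the law of $B$ for $X=X_j$, and write $L=L_j$. Then $\beta$ is supported on an interval of length $O(L)$, and $\sum_b\beta(b)^2\ll L^{-1+3\eta}$. Two applications of H\"older's inequality give
$$
|\widehat\nu_j(\theta)|^{4n^2}\le\Big|\sum_{b,b'}\beta(b)\beta(b')e(\theta bb')\Big|\ll L^{-1+3\eta}\Big(\sum_{|h|\ll L}\min(L,\|h\theta\|^{-1})\Big)^{1/2}.
$$
By Dirichlet's theorem there is a reduced fraction with denominator $q\le L^{2-\e}$ and $\|q\theta\|\le L^{\e-2}$. Since $H_j(\theta)>N_j^\e$, we must have $q\ge L^\e$. By \cite[Lemma 2.2]{Va}, the last sum is $O((L^2/q+L+q)\log L)$. So the whole expression is $O(L^{3\eta-\e/2}\log L)$, and $3\eta=\e/4$.
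\end{proof}

\begin{proof}[Proof of Proposition \ref{P:measure}]
We first show that, for some $\tau'>0$ and uniformly in large $J$,
\begin{equation}\label{E:decay}
|\widehat\nu_J(\theta)|\ll H_J(\theta)^{-\tau'}.
\end{equation}
We may assume that $H=H_J(\theta)$ is large. Since $H\le N_J$, Lemma \ref{L:minor} settles the case $H>N_J^\e$. Otherwise let $j\le J$ be least with $N_j\ge H^{10}$. As $N_j\le N_{j-1}^{8/\alpha}$, we have $N_j^\e\le H^{1/10}$.

Write $\theta=b/q+\beta$ with $(b,q)=1$ and $H=q+N_Jq|\beta|$. Let $u$ be the product of the factors of level greater than $j$. Then $N_J/N_j\le u\ll N_J/N_j$, and $\widehat\nu_J(\theta)=\E_u\widehat\nu_j(u\theta)$.

Suppose that $H_j(u\theta)\le H^{1/10}$, with the minimum attained at $q'$. Both $|q'u\beta|$ and $\|q'u\theta\|$ are at most $H^{-8}$, and $q\le H$. So $q\mid q'u$ and $|q'u\beta|=\|q'u\theta\|$. It follows that $q\le H^{1/10}\gcd(u,q)$ and $N_J|\beta|\le H^{1/10}$. This forces $\gcd(u,q)\ge H^{1/2}$, which by \eqref{E:gcd} has probability $O(H^{-\kappa/5})$. For all other $u$, Lemma \ref{L:minor} gives $|\widehat\nu_j(u\theta)|\le H^{-\tau}$. This proves \eqref{E:decay}.

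Take $\nu=\nu_J$ and $D=\prod_{i\le J}d_i^{2m}$, and let $N\asymp N_J$ be the largest point in the support of $\nu$. Then $D\cdot\operatorname{supp}\nu\subset S$. If $p\asymp N$ is prime, there are $O(H^2)$ residues $\xi$ with $H_J(\xi/p)\le H$. So \eqref{E:decay} gives \eqref{E:flat} for any $r\ge3/\tau'$.
\end{proof}

\section{The structure theorem}

Throughout this section, $S$ has polynomial growth and $\bX$ is $S$-stationary.

\subsection{The nilfactor is characteristic.}

\begin{proposition}\label{P:char}
Let $f_0,\dots,f_m$ be $\tau$-invariant, and suppose that $\int\prod_iT^if_i\,d\mu\ne0$. Then $\E(f_i|\cZ)\ne0$ for every $i$.
\end{proposition}
\begin{proof}
We may assume that $m\geq1$ and that the functions are bounded by $1$. Let $c_0$ be the integral, and let $f$ be any one of the $f_i$.

{\bf Step 1.} Take $N$, $D$ and $\nu$ from Proposition \ref{P:measure}, and a prime $p$ between $2(m+1)N$ and $4(m+1)N$. For $x\in X$, define functions on $\Z_p=[1,p]$ by
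$$
F_0^x(n)={\bf 1}_{[1,N]}(n)f_0(T^{Dn}x),\qquad F_i^x(n)={\bf 1}_{[1,(m+1)N]}(n)f_i(T^{Dn}x)\quad(i\ge1).
$$
By \eqref{E:S},
$$
\int\E_{n\in\Z_p}\E_{s\sim\nu}\prod_iF_i^x(n+is)\,d\mu(x)=c_0N/p .
$$
So Theorem \ref{T:thin} gives $t\in\N$ and $c>0$, independent of $N$, such that $\int\|F_i^x\|_{U^t}^{2^t}d\mu\ge c$ for every $i$.

Let $Q=\{n:|n|\le\eta N\}$. By \eqref{E:mono}, the norm $\|F_i^x\|_{U^t}$ is at most the local seminorm of $F_i^x$ along $Q$. Integrating in $x$, we get $c\le\|f\|_{t,DQ}^{2^t}+O(\eta)$, where the error comes from the ends of the intervals. Fix $\eta$ small. Then $\|f\|_{t,DQ}\ge c_1>0$, with $c_1$ independent of $N$.

{\bf Step 2.} It remains to remove $D$. Since $f$ is $\tau$-invariant, its local seminorms do not change when the multiset is multiplied by an element of $S$. Fix $g\in S$ with $g\ge2$, and let $L\in\N$. Apply Theorem \ref{T:TZ} to the progressions $g^{iL}DQ$ with $1\le i\le n$, where $\e$ is determined by $t$ and $c_1$, and $n=\lceil2/\e\rceil$. Some pair with $i\ne j$ has seminorm at least $\e/2$. After cancelling a power of $g$, this reads
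$$
\|f\|_{2t-1,Q'}\ge\e/2,\qquad Q'=D(\e Q+q\,\e Q),
$$
where $g^L\le q\le g^{nL}$.

In total variation, $Q'/D$ is within $O(1/q+q/N)$ of the uniform distribution on an interval of length comparable to $qN$. Choose $s\in S$ in $D\cdot[1,N]$, and fix $L_0\in\N$. If we let $N\to\infty$ and then $L\to\infty$, the distance between $Q'$ and $Q'+s[1,L_0]$ tends to $0$. By \eqref{E:mono},
$$
\e/2-o(1)\le\|f\|_{2t-1,\,s[1,L_0]}=\|f\|_{2t-1,[1,L_0]}.
$$
Letting $L_0\to\infty$ gives $\|f\|_{2t-1}\ge\e/2$.
\end{proof}

\subsection{Proof of the Main Theorem.}
{\bf Step 1.} The map $\tau_s$ is a factor map from $(X,T^s)$ to $(X,T)$, and these two systems have the same factor $\cZ$. So $\E(f\circ\tau_s|\cZ)=\E(f|\cZ)\circ\tau_s$. In particular, the algebra $\F_\cZ$ generated by the functions $\E(f|\cZ)$, $f\in\F_0$, consists of $\tau$-invariant functions. Let $\cY\subset\cZ$ be the factor that it generates.

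Let $f_i\in\F_0$ and $g_i\in\F_\cZ$. Proposition \ref{P:char} lets us replace each $f_i$ in turn by $\E(f_i|\cZ)$, so
$$
\int\prod_iT^i(f_ig_i)\,d\mu=\int\prod_iT^i\big(\E(f_i|\cZ)\,g_i\big)\,d\mu .
$$
Hence the coordinates are independent over $\cY$, and $\bX$ is a relatively weak mixing extension of $\cY$. Since $\cZ$ is distal, this forces $\cZ=\cY$. This proves (ii).

{\bf Step 2.} The invariant sets belong to $\cZ$, so \eqref{E:main} holds on almost every ergodic component. Theorems \ref{T:Th} and \ref{T:HK} give the first assertion of (i).

{\bf Step 3.} Suppose that every prime divides an element of $S$, and that a set of components of positive measure is not totally ergodic. Then for some prime $q$ there is a bounded $\chi\ne0$ with $T\chi=e(1/q)\chi$. Choose $f_i\in\F_0$ with $\int\bar\chi\prod_{|i|\le m}T^if_i\,d\mu\ne0$.

Let $s\in S$ be divisible by $q^\ell$, and put $\chi_s=\chi\circ\tau_s$. Then $T^s\chi_s=e(1/q)\chi_s$. So $\chi_s$ is a sum of eigenfunctions whose eigenvalues are roots of unity of order divisible by $q^{\ell+1}$. By \eqref{E:main},
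$$
\int\bar\chi\prod_iT^if_i\,d\mu=\int\bar\chi_s\prod_iT^{si}\,\E(f_i|\cZ)\,d\mu .
$$
On a typical ergodic component, the functions $\E(f_i|\cZ)$ can be approximated in $L^2$ by uniformly bounded functions on a single nilsystem factor. Only finitely many eigenvalues of an ergodic nilsystem are roots of unity. So the integral on the right, taken over that component, tends to $0$ as $\ell\to\infty$. By dominated convergence the left side is $0$, a contradiction. \qed

\end{document}
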